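\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restated}{Theorem~\ref{grid}}
\DeclareMathOperator{\dist}{dist}
\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent(\thetbox) \emph{#1}\par\medskip}

\title[Separators, random grids and tree decompositions]{Separators, random grids and tree decompositions\\ with bags covered by few balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that if every weighting of a graph has a balanced separator covered by $k$ balls of radius $r$, then the graph has a tree decomposition whose bags are covered by $5k+2$ balls of radius $20kr$. This settles a conjecture of Abrishami, Czy\.zewska, Kluk, Pilipczuk, Pilipczuk and Rz\k{a}\.zewski. In hereditary classes, radius one can be preserved. We then identify the obstruction to such decompositions: the coarse Grid Theorem and the coarse Menger Theorem, both known to be false, hold in all graphs once the grid or the paths are allowed to be random.
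\end{abstract}
\maketitle

\section{Introduction}

Graphs here are finite, with no loops or parallel edges. For a graph $G$ and $X\subseteq V(G)$, let $N^r[X]$ be the set of vertices at distance at most $r$ from $X$, and let $N[X]=N^1[X]$. We say that $X$ \emph{dominates} every subset of $N[X]$. A \emph{ball of radius $r$} is a set $N^r[x]$ with $x\in V(G)$. A \emph{tree decomposition} of $G$ assigns a set of vertices, called a \emph{bag}, to each node of a tree, so that the ends of each edge share a bag and the nodes whose bags contain a given vertex form a non-empty subtree. The \emph{treewidth} of $G$ is the least $k$ for which all bags can be given size at most $k+1$.

Much recent work asks which hereditary classes have good tree decompositions. If ``good'' means that the bags are small, then the answer is restrictive. Sintiari and Trotignon \cite{ST} constructed $K_4$-free graphs of arbitrarily large treewidth with no \emph{even hole} (induced cycle of even length). For the larger class of (theta, prism)-free graphs, which contain no induced subdivision of $K_{2,3}$ and no line graph of one, the price of small bags is known exactly.

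\begin{theorem}[Abrishami, Alecu, Chudnovsky, Hajebi and Spirkl \cite{VIII}]\label{forest}
Let $H$ be a graph. The (theta, prism)-free graphs with no induced $H$ and no $K_t$ have bounded treewidth for every $t$ precisely when $H$ is a forest.
\end{theorem}

To describe such classes in full, with no forest and no clique excluded, one must accept large bags and ask instead that they be local. Call a set of vertices \emph{$(k,r)$-coverable} if it lies in the union of at most $k$ balls of radius $r$. A \emph{$(k,r)$-tree decomposition} is one whose bags are $(k,r)$-coverable. This notion has a geometric meaning: a class of connected graphs admits $(k,r)$-tree decompositions for some fixed $k,r$ if and only if its members are uniformly quasi-isometric to graphs of bounded treewidth \cite{Hick,NSS1}.

The theory of treewidth rests on three classical results: the equivalence with balanced separators \cite{GM2}, the Grid Theorem \cite{GM5} and Menger's theorem. The last two are both behind Theorem~\ref{forest}. We prove a counterpart of each of the three for coverable sets, valid in all graphs.

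We begin with separators. A \emph{weighting} of $G$ is a map $w:V(G)\to\mathbb R_{\ge0}$, extended additively to sets. A set $S$ is a \emph{$w$-balanced separator} if every component of $G\setminus S$ has weight at most $w(G)/2$. In every tree decomposition, some bag is a $w$-balanced separator. Abrishami, Czy\.zewska, Kluk, Pilipczuk, Pilipczuk and Rz\k{a}\.zewski \cite{ACKPPR} conjectured the converse: if every weighting of $G$ has a $(k,r)$-coverable balanced separator, then $G$ has a $(k',r')$-tree decomposition, where $k',r'$ depend only on $k,r$. They proved this with bounds that grow with $|V(G)|$, and also for graphs of bounded doubling dimension. Chudnovsky and Hickingbotham \cite{CH} treated the case $r=1$ for graphs with no induced $K_{t,t}$. We prove the conjecture, with linear bounds.

\begin{theorem}\label{separators}
Let $k,r\ge1$ be integers. If every weighting of a graph $G$ has a $(k,r)$-coverable balanced separator, then $G$ has a $(5k+2,20kr)$-tree decomposition.
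\end{theorem}

Some increase in the radius is unavoidable, even for $k=r=1$ (Theorem~\ref{example}). We do not know whether the new radius must depend on $k$. For hereditary classes and radius one, however, there is no increase at all.

\begin{theorem}\label{hereditary}
Let $k\ge1$ be an integer and let $G$ be a graph. Suppose that for every induced subgraph $H$ of $G$, every $\{0,1\}$-valued weighting of $H$ has a balanced separator in $H$ dominated by at most $k$ vertices of $H$. Then $G$ has a tree decomposition in which every bag is dominated by at most $58k^2$ of its own vertices.
\end{theorem}

Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl \cite{XV} proved that even-hole-free graphs satisfy this hypothesis with an absolute constant $k$. Hence:

\begin{corollary}
There is a constant $c$ such that every even-hole-free graph has a tree decomposition in which every bag induces a graph of domination number at most $c$.
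\end{corollary}

Further classes satisfying the hypothesis are listed in \cite{DGM}. Gartland and Lokshtanov \cite{Gartland} conjectured that every class excluding a planar induced minor satisfies it. By Theorem~\ref{hereditary}, their conjecture is equivalent to its version for tree decompositions.

Next we ask what prevents a graph from having a $(k,r)$-tree decomposition. Write $[n]=\{1,\dots,n\}$. An \emph{$n$-grid} in $G$ is a family $(X_{ij}:i,j\in[n])$ of disjoint connected sets of vertices, with an edge between $X_{ij}$ and $X_{i'j'}$ whenever $|i-i'|+|j-j'|=1$. It is \emph{rooted at} a set $Z$ if $|Z|=n$ and each of $X_{11},\dots,X_{1n}$ contains a vertex of $Z$. Georgakopoulos and Papasoglu \cite{GP} conjectured that the obstruction is a ``fat'' grid, roughly one whose unrelated parts are far apart. Albrechtsen and Davies \cite{AD} disproved this.

So it can happen that every large grid in $G$ is pinched somewhere. We show that no particular place needs to be pinched often. A random family of disjoint subsets of $V(G)$ is \emph{$(d,\varepsilon)$-spread} if every fixed ball of radius $d$ meets two or more members of the family with probability at most $\varepsilon$.

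\begin{theorem}\label{grid}
For every integer $n\ge1$ there is an integer $K$ such that for every integer $d\ge1$ and every $\varepsilon>0$, there is an integer $R$ for which every graph $G$ has either
\begin{itemize}
\item a $(K,R)$-tree decomposition; or
\item a set $Z\subseteq V(G)$ and a $(d,\varepsilon)$-spread random $n$-grid rooted at $Z$.
\end{itemize}
In the second case, $G$ has no $(\ell,d)$-tree decomposition with $\ell<\min\{n/2,1/\varepsilon\}$.
\end{theorem}

Note that $Z$ is not random. Combining Theorems~\ref{separators} and \ref{grid} with \cite{Hick,NSS1} gives a characterization.

\begin{corollary}
The following are equivalent for a class $\mathcal G$ of connected graphs.
\begin{itemize}
\item The graphs in $\mathcal G$ are uniformly quasi-isometric to graphs of bounded treewidth.
\item For some $k,r$, every graph in $\mathcal G$ has a $(k,r)$-tree decomposition.
\item For some $k,r$, every weighting of a graph in $\mathcal G$ has a $(k,r)$-coverable balanced separator.
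\item For some $n,d$ and $\varepsilon>0$, no graph in $\mathcal G$ has a $(d,\varepsilon)$-spread random $n$-grid rooted at a fixed set.
\end{itemize}
\end{corollary}

Menger's theorem is repaired in the same way. A \emph{$k$-linkage from $A$ to $B$} is a set of $k$ disjoint $A$--$B$ paths.

\begin{theorem}\label{menger}
For all integers $k,d\ge1$ and every $\varepsilon>0$, there is an integer $r$ such that for every graph $G$ and all $A,B\subseteq V(G)$, either some $(k-1,r)$-coverable set meets every $A$--$B$ path, or there is a $(d,\varepsilon)$-spread random $k$-linkage from $A$ to $B$.
\end{theorem}

With $\varepsilon=0$ this is the coarse Menger conjecture \cite{AHJKW,GP}. Nguyen, Scott and Seymour disproved that conjecture \cite{NSS}, even when $k-1$ is replaced by any function of $k$ and $d$ \cite{NSS4}. Versions of it are known for restricted classes of graphs; see \cite{Albrechtsen,BPP,Liu}.

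Here is an outline of the proofs. For Theorem~\ref{separators} we follow the recursion of Robertson and Seymour, which repeatedly cuts the boundary of the undecomposed part of $G$ in half. The difficulty is that one ball of the separator may cut through every ball covering the boundary, while merging these balls makes the radius grow at each step. We therefore cover the boundary by balls of \emph{pairwise different} radii. An exchange argument shows that $k$ of the balls centered beyond the separator can then do the work of all of them, using the same list of radii.

For Theorems~\ref{grid} and \ref{menger}, we show that the balls near a shortest linkage fall into a bounded number of classes, each of which can be contracted with little distortion. We contract a random class, find new linkages, and repeat. A fixed ball is contracted with probability bounded away from zero whenever it causes trouble, so it seldom does.

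Section~\ref{sec:prelim} collects the tools we need. Sections~\ref{sec:balls} and \ref{sec:one} contain the proofs of Theorems~\ref{separators} and \ref{hereditary}. Section~\ref{sec:thin} studies shortest linkages, and Section~\ref{sec:grids} deduces Theorems~\ref{menger} and \ref{grid}.

\section{Preliminaries and known tools}\label{sec:prelim}

We identify a set of vertices with the subgraph it induces, and write $N(X)=N[X]\setminus X$. Connected sets are non-empty. Paths need not be induced, and may have only one vertex. We use Menger's theorem in this form: the largest size of a linkage from $A$ to $B$ equals the smallest size of a set meeting all $A$--$B$ paths.

Two sets \emph{touch} if they intersect or are joined by an edge. The next lemma is the Helly property for subtrees of a tree.

\begin{lemma}\label{helly}
If the members of a family of connected sets touch pairwise, then every tree decomposition has a bag meeting all of them.
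\end{lemma}

Applied to the connected sets of weight more than $w(G)/2$, this gives a bag that is a $w$-balanced separator.

The following lemma is the recursion of Robertson and Seymour \cite{GM2}, in a form we can use twice. A \emph{territory} in $G$ is a pair $(W,C)$ of disjoint sets, where $C$ is connected and $N(C)\subseteq W$.

\begin{lemma}\label{recursion}
Let $\mathcal T$ be a set of territories in $G$, and let $\mathcal B$ be a family of subsets of $V(G)$. Suppose that for every $(W,C)\in\mathcal T$ there exists $B\in\mathcal B$ such that
\begin{itemize}
\item $W\subseteq B\subseteq W\cup C$ and $B\cap C\ne\emptyset$; and
\item for every component $C'$ of $C\setminus B$, there exists $W'\subseteq B$ with $(W',C')\in\mathcal T$.
\end{itemize}
Then for every $(W,C)\in\mathcal T$, the graph $W\cup C$ has a tree decomposition with all bags in $\mathcal B$, one of which contains $W$.
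\end{lemma}

\begin{proof}
Use induction on $|C|$. For each $C'$, take such a tree decomposition of $W'\cup C'$, and join a node whose bag contains $W'$ to one new node with bag $B$. Every edge of $W\cup C$ lies in $B$ or in some $W'\cup C'$. Also, $W'\cup C'$ meets $B$, and the sets arising from other components, only in $W'$. So the result is a tree decomposition.
\end{proof}

Finally, we need a rooted form of the Grid Theorem.

\begin{theorem}[Marx, Seymour and Wollan \cite{MSW}]\label{rooted}
For every $n\ge1$ there is an integer $\kappa=\kappa(n)\ge n$ with the following property. Let $w$ be a weighting of a graph $H$. Suppose that for every set $S$ of at most $\kappa$ vertices, some component of $H\setminus S$ has weight more than $2w(H)/3$. Then $H$ has an $n$-grid rooted at a set of vertices of positive weight.
\end{theorem}

The result in \cite{MSW} is phrased for tangles: given a tangle of sufficiently large order, if a set of $n$ vertices is not contained in the small side of any separation of order less than $n$, then some $n$-grid is rooted at it. To obtain the form above, note that the hypothesis defines a tangle of order $\kappa+1$, whose small sides are those of weight less than $w(H)/3$. No small side contains the support of $w$. So the support has rank $\kappa+1$ in the matroid of the tangle \cite{GM10}, and any $n$ of its vertices that are independent in this matroid can serve as roots.

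\section{Balls of many sizes}\label{sec:balls}

We start with the exchange argument.

\begin{lemma}\label{exchange}
Let $s\ge k\ge1$ and $r\ge1$, and let $S$ be a $(k,r)$-coverable set in a connected graph $G$. Let $\rho_1>\dots>\rho_s$ be numbers, consecutive ones differing by at least $4r$. Then for all $c_1,\dots,c_s\in V(G)$ there exist $c'_1,\dots,c'_k\in V(G)$ such that for every $p\in S$,
\[
\max_{j\in[k]}\bigl(\rho_j-\dist(p,c'_j)\bigr)\ \ge\ \max_{j\in[s]}\bigl(\rho_j-\dist(p,c_j)\bigr).
\]
\end{lemma}

\begin{proof}
For a sequence $a=(a_1,\dots,a_t)$ of vertices with $t\le s$, let $h_a(p)=\max_{j\in[t]}(\rho_j-\dist(p,a_j))$. Let $c=(c_1,\dots,c_s)$, and let $c^i$ be obtained from $c$ by deleting its $i$th term. By induction on $s$, it is enough to show that if $s>k$, then $h_{c^i}\ge h_c$ on $S$ for some $i$.

Suppose not. For each $i\in[s]$, choose $p_i\in S$ with $h_{c^i}(p_i)<h_c(p_i)$. In $c^i$, every remaining term is paired with a number at least as large as in $c$. Hence $h_c(p_i)=\rho_i-\dist(p_i,c_i)$.

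Since $s>k$, there exist $i<j$ such that $p_i$ and $p_j$ lie in a common ball of radius $r$, and so $\dist(p_i,p_j)\le2r$. The term $c_j$ has position $j-1$ in $c^i$, and the term $c_i$ has position $i$ in $c^j$. Therefore
\begin{align*}
\rho_{j-1}-\dist(p_i,c_j)&<\rho_i-\dist(p_i,c_i),\\
\rho_i-\dist(p_j,c_i)&<\rho_j-\dist(p_j,c_j).
\end{align*}
Adding these gives
\[
\rho_{j-1}-\rho_j<\bigl(\dist(p_i,c_j)-\dist(p_j,c_j)\bigr)+\bigl(\dist(p_j,c_i)-\dist(p_i,c_i)\bigr)\le4r,
\]
a contradiction. This proves Lemma~\ref{exchange}.
\end{proof}

The main result of this section only requires separators for short sequences of vertices, which will matter in Section~\ref{sec:grids}. The terms of a sequence need not be distinct.

\begin{theorem}\label{sequences}
Let $k,r\ge1$ and $m\ge2k+1$ be integers, and let $G$ be a graph. Suppose that for all $c_1,\dots,c_m\in V(G)$, there is a $(k,r)$-coverable set $S$ such that for every component $D$ of $G\setminus S$, at least $2k+1$ indices $j$ satisfy $c_j\notin D$. Then $G$ has an $(m+k+1,4mr)$-tree decomposition.
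\end{theorem}

\begin{proof}
The hypothesis passes to components, so we may assume that $G$ is connected. For $j\in[m]$, let $\rho_j=4r(m+1-j)$. Let $\mathcal T$ be the set of territories $(W,C)$ for which there exist $c_1,\dots,c_m\in V(G)$ with
\[
W\subseteq N^{\rho_1}[c_1]\cup\dots\cup N^{\rho_m}[c_m].
\]
Let $\mathcal B$ be the family of $(m+k+1,4mr)$-coverable sets. Since $(\emptyset,V(G))\in\mathcal T$, it suffices to check the hypothesis of Lemma~\ref{recursion}.

Take $(W,C)$ and $c_1,\dots,c_m$ as above. Let $S$ be the set given for this sequence, say $S\subseteq N^r[X]$ with $|X|\le k$. Choose $v\in C$ and let $B=W\cup(S\cap C)\cup\{v\}$. Then $B\in\mathcal B$, and the first bullet of Lemma~\ref{recursion} holds. Let $C'$ be a component of $C\setminus B$. As $N(C')\subseteq B$, it remains to show:

\sta{\label{child} The territory $(N(C'),C')$ belongs to $\mathcal T$.}

Let $D$ be the component of $G\setminus S$ containing $C'$, and let $I=\{j:c_j\notin D\}$. Then $|I|\ge2k+1$. Let $I_0$ consist of the $k$ smallest members of $I$. We define new centers $c'_1,\dots,c'_m$ as follows.
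\begin{itemize}
\item For $j\notin I$, let $c'_j=c_j$.
\item The vertices $c'_j$ with $j\in I_0$ are given by Lemma~\ref{exchange}, applied to $S$, $(\rho_j:j\in I)$ and $(c_j:j\in I)$.
\item The remaining centers, of which there are at least $k+1$, include all vertices of $X\cup\{v\}$.
\end{itemize}
Let $z\in N(C')$. We must find $i$ with $\dist(z,c'_i)\le\rho_i$. If $z\in S\cup\{v\}$, a center of the third kind will do. Otherwise $z\in W\cap D$, and so $\dist(z,c_j)\le\rho_j$ for some $j$. We may assume that $j\in I$. Then a shortest path from $z$ to $c_j$ leaves $D$, and hence contains a vertex $p\in S$. Some $i\in I_0$ satisfies $\rho_i-\dist(p,c'_i)\ge\rho_j-\dist(p,c_j)$, and consequently
\[
\dist(z,c'_i)\le\dist(z,p)+\dist(p,c_j)+\rho_i-\rho_j=\dist(z,c_j)+\rho_i-\rho_j\le\rho_i.
\]
This proves \eqref{child}, and with it Theorem~\ref{sequences}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{separators}]
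Let $m=4k+1$. Given $c_1,\dots,c_m$, let $w(v)=|\{j:c_j=v\}|$. Every component left by a $w$-balanced separator contains at most $2k$ terms of the sequence. So Theorem~\ref{sequences} applies, with $m+k+1=5k+2$ and $4mr\le20kr$.
\end{proof}

The proof is constructive. By trying all sets $X$ at each step, one can in time $|V(G)|^{k+O(1)}$ either find a $(5k+2,20kr)$-tree decomposition or conclude that there is no $(k,r)$-tree decomposition.

\section{Staying at radius one}\label{sec:one}

When separators are available in all induced subgraphs, we may hide the boundary vertices that have many dominators before asking for a separator. These vertices remain dominated as long as we discard only a few dominators at a time.

\begin{proof}[Proof of Theorem~\ref{hereditary}]
Neighborhoods are taken in $G$ throughout. Call $L\subseteq V(G)$ \emph{sparse} if $|L|\le56k^2$ and every non-empty induced subgraph of $L$ has a vertex of degree at most $2k+1$. Let $\mathcal T$ be the set of territories $(L\cup N(C),C)$, where $L$ is sparse and $C$ is a component of $G\setminus N[L]$. Let $\mathcal B$ be the family of sets dominated by at most $58k^2$ of their own vertices. Since $(\emptyset,C)\in\mathcal T$ for every component $C$ of $G$, it suffices to check the hypothesis of Lemma~\ref{recursion}.

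Fix such $L$ and $C$, and choose $v\in C$. No vertex of $C$ has a neighbor in $L$, the set $N(C)$ is disjoint from $L$, and every vertex of $N(C)$ has a neighbor in $L$.

\sta{\label{step} There exists $X\subseteq L\cup N[C]$ with $v\in X$ and $|X|\le k+1$, such that every component $C'$ of $C\setminus N[X]$ is a component of $G\setminus N[L']$ for some sparse $L'\subseteq L\cup X$.}

If $|L|<56k^2$, take $X=\{v\}$ and $L'=L\cup\{v\}$. So assume that $|L|=56k^2$. The graph $L$ has at most $(2k+1)|L|$ edges. Thus the set $M$ of its vertices of degree less than $8k+4$ satisfies $|M|\ge28k^2$. Let $Y$ be the set of vertices in $N(C)$ with at least $k+2$ neighbors in $L$, and let
\[
H=M\cup(N[C]\setminus Y).
\]
Then $|N[x]\cap M|\le8k+4$ for every $x\in H$. By hypothesis, there exists $X_0\subseteq H$ with $|X_0|\le k$ such that every component of $H\setminus N[X_0]$ contains at most half of $M$. Let $X=X_0\cup\{v\}$.

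Let $C'$ be a component of $C\setminus N[X]$, and let $D$ be the component of $H\setminus N[X_0]$ containing it. We have
\[
|M\setminus(D\cup N[X_0])|\ge14k^2-k(8k+4)\ge k+1.
\]
Choose $M'\subseteq M\setminus(D\cup N[X_0])$ with $|M'|=k+1$, and let $L'=(L\setminus M')\cup X$. Then $|L'|\le|L|$. Every vertex of $X\setminus L$ has at most $k+1$ neighbors in $L$ and at most $k$ in $X$, so $L'$ is sparse.

The set $C'$ is disjoint from $N[L']$, so we only need to show that every $z\in N(C')$ lies in $N[L']$. We may assume that $z\notin N[X]$, and then $z\in N(C)$. If $z\in Y$, then $z$ has more than $|M'|$ neighbors in $L$, and one of them is in $L'$. If $z\notin Y$, then $z\in D$. The vertices of $M'$ lie in components of $H\setminus N[X_0]$ other than $D$, so $z$ has no neighbor in $M'$. Again $z$ has a neighbor in $L\setminus M'$. This proves \eqref{step}.\medskip

Let $B=L\cup N(C)\cup(N[X]\cap C)$. This set contains $L\cup X$ and is dominated by it, and $|L\cup X|\le58k^2$. So $B\in\mathcal B$. Moreover $v\in B\cap C$, and $L'\cup N(C')\subseteq B$ for all $C'$ and $L'$ as in \eqref{step}. Hence Lemma~\ref{recursion} applies.
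\end{proof}

The hypothesis on induced subgraphs cannot be dropped.

\begin{theorem}\label{example}
For every $K\ge1$ there is a graph with no $(K,1)$-tree decomposition in which every weighting has a $(1,1)$-coverable balanced separator.
\end{theorem}

\begin{proof}
Let $V=\mathbb F_2^{K+1}\setminus\{0\}$ and $n=3K+1$. Start with the vertex set $[n]^2\times V$, making distinct vertices $(i,j,a)$ and $(i',j',a')$ adjacent if $|i-i'|+|j-j'|\le1$. Add a clique $\{u_b:b\in V\}$, with $u_b$ adjacent to $(i,j,a)$ if and only if $a\cdot b=1$. Every vertex lies in $N[u_b]$ for more than half of all $b\in V$. So for every weighting, some $N[u_b]$ carries at least half of the weight, and is a balanced separator.

The sets $Q(i,j,a)=\{(i',j',a):i'=i\text{ or }j'=j\}$ are connected and touch pairwise. Let $|X|\le K$. Choose $a\in V$ orthogonal to all $b$ with $u_b\in X$. Choose $i,j\in[n]$ with $|i-i'|\ge2$ and $|j-j'|\ge2$ for all $(i',j',a')\in X$. Then $N[X]$ misses $Q(i,j,a)$, and the result follows from Lemma~\ref{helly}.
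\end{proof}

\section{Shortest linkages are thin}\label{sec:thin}

A set $U\subseteq V(G)$ is \emph{$(c,d)$-thin} if there are families $\mathcal F_1,\dots,\mathcal F_c$ of subsets of $V(G)$ such that
\begin{itemize}
\item the members of each $\mathcal F_i$ are pairwise disjoint, and each of them induces a connected graph of diameter at most $4d$; and
\item every ball of radius $d$ that meets $U$ is contained in a member of some $\mathcal F_i$.
\end{itemize}
The families may be empty. The union of a $(c,d)$-thin set and a $(c',d)$-thin set is $(c+c',d)$-thin.

A $k$-linkage from $A$ to $B$ is \emph{shortest} if no $k$-linkage from $A$ to $B$ has fewer vertices. We show that shortest linkages are thin, whatever the rest of the graph looks like. The first step arranges their vertices along a line.

\begin{lemma}\label{intervals}
Let $U$ be the vertex set of a shortest $k$-linkage from $A$ to $B$ in a graph $G$. There are non-empty finite intervals of integers $(J_u:u\in U)$ such that
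\begin{itemize}
\item every integer belongs to $J_u$ for at most $k$ vertices $u$; and
\item if distinct $u,v\in U$ are joined by a path of length $\ell$ with no internal vertex in $U$, then $\min J_v\le\max J_u+\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Form the usual network with a source $s$, a sink $t$, and nodes $v^-,v^+$ for each $v\in V(G)$. Each arc $v^-v^+$ has capacity one and cost one. The other arcs have infinite capacity and cost zero. They are $sa^-$ for $a\in A$, $b^+t$ for $b\in B$, and $u^+v^-$ for each ordered pair $u,v$ of adjacent vertices.

Every integral flow of value $k$ contains a $k$-linkage, so our linkage gives a cheapest such flow. Thus its residual network has no cycle of negative cost. Consequently there is an integer-valued function $\pi$ on the nodes such that $\pi(y)-\pi(x)$ is at most the cost of $xy$ for every residual arc $xy$. In particular:
\begin{itemize}
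\item $\pi(v^-)\le\pi(u^+)$ for adjacent $u,v$, with equality if $v$ is the successor of $u$ on a path of the linkage;
\item $\pi(v^+)\le\pi(v^-)+1$ for $v\notin U$, and $\pi(v^+)\ge\pi(v^-)+1$ for $v\in U$.
\end{itemize}
For $u\in U$, let $J_u=\{\pi(u^-),\dots,\pi(u^+)-1\}$. These intervals are non-empty, and those along one path of the linkage are disjoint. This gives the first assertion. For the second, summing along the path gives $\pi(v^-)\le\pi(u^+)+\ell-1$.
\end{proof}

We now group balls by a vertex of least rank that they contain. This is how Grohe, Kreutzer and Siebertz \cite{GKS} construct neighborhood covers from vertex orderings.

\begin{theorem}\label{thin}
For all $k,d\ge1$, the vertex set $U$ of a shortest $k$-linkage is $(2k^2(4d+1),d)$-thin.
\end{theorem}

\begin{proof}
Take the intervals from Lemma~\ref{intervals}. The \emph{rank} of $u\in U$ is the number of $v\in U$ with $J_u\subsetneq J_v$. It lies in $\{0,\dots,k-1\}$, and if $J_u\subsetneq J_v$ then $u$ has larger rank than $v$.

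\sta{\label{few} If $v\in U$ has rank at least $j$, then $J_v$ meets $J_u$ for at most $2k$ vertices $u$ of rank $j$.}

Indeed, such an interval $J_u$ is not properly contained in $J_v$, so it contains an end of $J_v$. This proves \eqref{few}.\medskip

Assign each ball of radius $d$ that meets $U$ to a vertex of least rank among the vertices of $U$ in the ball. Let $F_u$ be the union of the balls assigned to $u$. Every vertex of $F_u$ is joined to $u$ by a path in $F_u$ of length at most $2d$. Also, no vertex of $F_u\cap U$ has smaller rank than $u$. For each $j$, list the vertices $u$ of rank $j$ in non-decreasing order of $\min J_u$. Let $q=2k(4d+1)$.

\sta{\label{close} If $u,u'$ have rank $j$ and $F_u\cap F_{u'}\neq\emptyset$, then their positions in the list differ by less than $q$.}

There is a path $P$ from $u$ to $u'$ in $F_u\cup F_{u'}$ with at most $4d+1$ vertices. Every vertex of $P\cap U$ has rank at least $j$. Let $J$ be the smallest interval containing $J_v$ for all $v\in P\cap U$. Apply Lemma~\ref{intervals}, in both directions, to the subpaths of $P$ between successive vertices of $U$. It follows that at most $|P\setminus U|$ integers of $J$ lie outside these intervals $J_v$. So by \eqref{few}, at most $2k|P\cap U|+k|P\setminus U|\le q$ vertices of rank $j$ have intervals meeting $J$. These include $u$, $u'$ and every vertex listed between them. This proves \eqref{close}.\medskip

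Sort the non-empty sets $F_u$ into $kq$ families according to the rank of $u$ and its position modulo $q$. By \eqref{close}, the members of each family are disjoint. This proves Theorem~\ref{thin}.
\end{proof}

\section{From contractions to grids}\label{sec:grids}

An \emph{$r$-partition} of $G$ is a partition $\mathcal Q$ of $V(G)$ into \emph{parts}, each inducing a connected graph of diameter at most $r$. The graph $G/\mathcal Q$ has vertex set $\mathcal Q$, with two parts adjacent if an edge of $G$ joins them. Any $k$ parts have a $(k,r)$-coverable union.

\begin{lemma}\label{random}
For all integers $c,d\ge1$ and every $\varepsilon>0$, there is an integer $r=r(c,d,\varepsilon)\ge1$ with the following property. Let $G$ be a graph, and for every $r$-partition $\mathcal Q$ of $G$ let $U_{\mathcal Q}$ be a $(c,d)$-thin set in $G/\mathcal Q$. Then there is a random $r$-partition $\mathcal Q$ for which the family of parts $U_{\mathcal Q}$ is $(d,\varepsilon)$-spread in $G$.
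\end{lemma}

\begin{proof}
Let $t=\lceil c/\varepsilon\rceil$ and $r=(4d+1)^t$. We define random partitions $\mathcal Q_0,\dots,\mathcal Q_t$ such that every part of $\mathcal Q_i$ induces a connected graph of diameter less than $(4d+1)^i$. The parts of $\mathcal Q_0$ are singletons. Given $\mathcal Q_i$, take $c$ families witnessing that $U_{\mathcal Q_i}$ is thin, and choose one of them uniformly at random. Obtain $\mathcal Q_{i+1}$ by merging, for each member of this family, the parts in that member. Any two vertices of a new part are joined within it by a path through at most $4d+1$ old parts, using at most $(4d+1)^i$ vertices of each. So the bound on the diameter is maintained.

Fix $x\in V(G)$. For $0\le i<t$, let $E_i$ be the event that $N^d[x]$ meets two parts belonging to $U_{\mathcal Q_i}$.

\sta{\label{sum} We have $\sum_{i=0}^{t-1}\mathbb P(E_i)\le c$.}

Let $E'_i$ be the event that $E_i$ occurs and $N^d[x]$ lies in one part of $\mathcal Q_{i+1}$. Condition on $\mathcal Q_i$, and suppose that $E_i$ occurs. In $G/\mathcal Q_i$, the ball of radius $d$ around the part containing $x$ includes all parts meeting $N^d[x]$. In particular it meets $U_{\mathcal Q_i}$, and so it lies in a member of one of the $c$ families. Hence $\mathbb P(E'_i)\ge\mathbb P(E_i)/c$. Since parts are never split, $E'_i$ excludes $E_j$ for all $j>i$. So the events $E'_i$ are disjoint. This proves \eqref{sum}.\medskip

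Let $\mathcal Q=\mathcal Q_i$, where $i\in\{0,\dots,t-1\}$ is uniform and independent of the other choices. By \eqref{sum}, the probability that $N^d[x]$ meets two members of $U_{\mathcal Q}$ is at most $c/t\le\varepsilon$. The construction does not depend on $x$, so this proves Lemma~\ref{random}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{menger}]
Let $r=r(2k^2(4d+1),d,\varepsilon)$, and suppose that no $(k-1,r)$-coverable set meets all $A$--$B$ paths. Let $\mathcal Q$ be an $r$-partition. By Menger's theorem, $G/\mathcal Q$ has a $k$-linkage from the parts meeting $A$ to the parts meeting $B$. Choose a shortest one. Its vertex set $U_{\mathcal Q}$ is thin by Theorem~\ref{thin}. For each of its paths, choose an $A$--$B$ path of $G$ within the union of the parts on that path. This gives a $k$-linkage in $G$, and a ball that meets two of its paths meets two members of $U_{\mathcal Q}$. Now apply Lemma~\ref{random}.
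\end{proof}

It remains to prove Theorem~\ref{grid}, which we recall.

\begin{restated}
For every integer $n\ge1$ there is an integer $K$ such that for every integer $d\ge1$ and every $\varepsilon>0$, there is an integer $R$ for which every graph $G$ has either
\begin{itemize}
\item a $(K,R)$-tree decomposition; or
\item a set $Z\subseteq V(G)$ and a $(d,\varepsilon)$-spread random $n$-grid rooted at $Z$.
\end{itemize}
In the second case, $G$ has no $(\ell,d)$-tree decomposition with $\ell<\min\{n/2,1/\varepsilon\}$.
\end{restated}

\begin{proof}
Let $k=\kappa(n)$ be as in Theorem~\ref{rooted}, and let
\[
m=6k+1,\quad K=m+k+1,\quad c=4^m\cdot2m^2(4d+1),\quad r=r(c,d,2^{-m}\varepsilon),\quad R=4mr.
\]
Suppose that $G$ has no $(K,R)$-tree decomposition. By Theorem~\ref{sequences}, there is a sequence $c_1,\dots,c_m$ of vertices such that for every $(k,r)$-coverable set $S$, some component of $G\setminus S$ contains at least $4k+1>2m/3$ of its terms.

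Let $\mathcal Q$ be an $r$-partition. For each part $Q$, let $w(Q)=|\{j:c_j\in Q\}|$, and let $W$ be the set of parts of positive weight. Then $|W|\le m$, and deleting at most $k$ vertices from $G/\mathcal Q$ always leaves a component of weight more than $2m/3$. For all $A,B\subseteq W$, choose a linkage from $A$ to $B$ in $G/\mathcal Q$ with as many paths as possible, and shortest subject to that. Let $U_{\mathcal Q}$ be the union of the vertex sets of these at most $4^m$ linkages. It is $(c,d)$-thin by Theorem~\ref{thin}, and it contains $W$ (take $A=B=W$). Let $H$ be the subgraph of $G/\mathcal Q$ induced by $U_{\mathcal Q}$.

\sta{\label{heavy} For every $S\subseteq V(H)$ with $|S|\le k$, some component of $H\setminus S$ has weight more than $2m/3$.}

Suppose not. Then the components of $H\setminus S$ can be divided into two groups, with unions $H_1$ and $H_2$, each of weight at most $2m/3$. Indeed, if some component has weight at least $m/3$, take it as $H_1$. Otherwise, add components to $H_1$ until its weight reaches $m/3$ or none remain.

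Let $A=W\setminus H_2$ and $B=W\setminus H_1$. Every $A$--$B$ path in $H$ meets $S$, so the linkage chosen for $A,B$ has at most $k$ paths. By Menger's theorem, some set $S'$ of at most $k$ vertices meets every $A$--$B$ path in $G/\mathcal Q$. Each component of $(G/\mathcal Q)\setminus S'$ is disjoint from $A$ or from $B$, and so has weight at most $\max\{w(H_1),w(H_2)\}\le2m/3$. This contradiction proves \eqref{heavy}.\medskip

By \eqref{heavy} and Theorem~\ref{rooted}, $H$ has an $n$-grid rooted at a subset of $W$. Replacing each of its members by the union of the parts in that member, we obtain an $n$-grid $\Gamma_{\mathcal Q}$ in $G$, rooted at some set $Z_{\mathcal Q}\subseteq\{c_1,\dots,c_m\}$.

Now choose $\mathcal Q$ at random as in Lemma~\ref{random}. A ball that meets two members of $\Gamma_{\mathcal Q}$ meets two members of $U_{\mathcal Q}$, so $\Gamma_{\mathcal Q}$ is $(d,2^{-m}\varepsilon)$-spread. Some set $Z$ satisfies $\mathbb P(Z_{\mathcal Q}=Z)\ge2^{-m}$. Conditioned on this event, $\Gamma_{\mathcal Q}$ is a $(d,\varepsilon)$-spread random $n$-grid rooted at $Z$, as required.

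For the last assertion, suppose that $G$ has such a random grid and also an $(\ell,d)$-tree decomposition, where $\ell<\min\{n/2,1/\varepsilon\}$. By Lemma~\ref{helly}, there is a bag $S$ such that no component of $G\setminus S$ contains more than half of $Z$. This bag is covered by at most $\ell$ balls of radius $d$. As $\ell\varepsilon<1$, with positive probability each of these balls meets at most one member of the grid. In that case $S$ misses some row and at least $n-\ell$ columns. Their union is connected and contains at least $n-\ell>n/2$ vertices of $Z$, a contradiction. This proves Theorem~\ref{grid}.
\end{proof}

\end{document}
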